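\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\hL}{{\widehat L}}
\newcommand{\al}{{\alpha}}
\newcommand{\ve}{{\varepsilon}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\reg}{reg}

\begin{document}
\title[Flag complexes without short induced cycles]{High dimensional flag complexes without short induced cycles: a triply exponential construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

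\begin{abstract}\noindent
For all $d\geq1$ and $\ell\geq4$ we construct a $d$-dimensional flag simplicial complex with nonzero homology in degree $d$ and no induced cycles of length $4,\dots,\ell$, whose number of vertices is at most triply exponential in $d$. The bounds given by earlier constructions are towers of exponentials whose height grows with $d$. It follows that an edge ideal in $n$ variables with linear syzygies can have regularity at least $(1-o(1))\log_2\log_2\log_2n$, and that a word hyperbolic right-angled Coxeter group with at most $n$ generators can have virtual cohomological dimension of this size. In characteristic zero the examples can be taken to be Cohen--Macaulay, and in that class the regularity is known to be $O(\log\log n)$. The complexes are explicit: the vertices are the conjugates of the grading derivations of a nilpotent Lie algebra over $\bbF_p$, and the faces are the sets of commuting vertices.
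\end{abstract}
\maketitle

\section{Introduction}\label{sec1}
A flag complex with homology in degree $d$ can have as few as $2d+2$ vertices, as the boundary of the cross-polytope shows. Once induced cycles of length four are forbidden, it is not clear that such a complex exists at all. In group theoretic terms, the question is whether word hyperbolic right-angled Coxeter groups can have arbitrarily large virtual cohomological dimension. Januszkiewicz and \'Swi\k{a}tkowski \cite{JS1} showed that they can. Other constructions, which exclude all induced cycles up to any given length, were found in \cite{Hag}, \cite{JS2}, \cite{ABJ}, \cite{JS3} and \cite{Osa}.

The size of these complexes is of interest in commutative algebra. The Stanley--Reisner ideal of a flag complex has linear syzygies for the first few steps exactly when the complex has no short induced cycles (see \cite{EGHP}), and its Castelnuovo--Mumford regularity is governed by the homology of induced subcomplexes. Dao, Huneke and Schweig \cite{DHS} proved that such an ideal in $n$ variables has regularity $O(\log n)$, which raised the problem of how fast the regularity can really grow. Constantinescu, Kahle and Varbaro \cite{CKV1}, \cite{CKV2} used the above constructions to show that it is unbounded, and in \cite{CKV2} they improved the upper bound to $O(\log\log n)$ in the Cohen--Macaulay case. In their examples each additional dimension costs an exponentiation of the number of vertices. The resulting lower bound on the regularity has the order of the iterated logarithm $\log^*n$. As far as we know, it has been open whether a tower of exponentials of fixed height suffices.

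The main goal of this paper is to show that three exponentials suffice. For instance, we obtain $d$-dimensional flag complexes without induced squares, with nonzero homology in degree $d$, and with $n$ vertices, where
\[
\log_2\log_2\log_2n\leq(1+o(1))d .
\]
A similar estimate holds when longer cycles are forbidden. Over a field of characteristic zero our complexes can be chosen to be Cohen--Macaulay. Thus the largest regularity of a Cohen--Macaulay edge ideal with linear syzygies lies between constant multiples of $\log\log\log n$ and $\log\log n$. We do not close this remaining gap of one logarithm.

Our complexes are coset complexes of finite $p$-groups. We start with the free Lie algebra over $\bbF_p$ on $d+1$ generators, and we kill every bracket which involves $j$ distinct generators and has length larger than $q^{j-1}$. Here $q$ depends only on the length of the cycles to be excluded, and $q=2$ for squares. The quotient has exponential nilpotency class, so its dimension is at most doubly exponential and its cardinality is at most triply exponential. We realize the vertices as the conjugates of the grading derivations. Adjacency then becomes a bilinear condition, namely the vanishing of a Lie bracket. Given a short path, we construct a block triangular representation in which the tensor product of the brackets at all the turns of the path appears as an obstruction to closing it up. The main point is to check that this representation satisfies the defining relations.

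Several ingredients come from earlier work. Retractions onto vertex stabilizers are used to produce developments without short cycles in \cite{JS1}, \cite{ABJ} and \cite{JS3}, and these constructions are the closest to ours. The unfoldings there have a separate generator for each of many cosets, and the saving here comes from using tensor products of adjoint representations instead. Detecting short words by triangular representations goes back to Magnus \cite{Mag}. Related algebraic constructions give graphs of large girth \cite{LU} and high dimensional expanders \cite{KO}. Our proof of the Cohen--Macaulay property combines Garland's method \cite{Gar}, in the form given in \cite{Opp}, with an argument of Ershov, Jaikin-Zapirain and Kassabov \cite{EJ}, \cite{EJK}.

\section{Preliminaries and main results}\label{sec2}
All simplicial complexes in this paper are finite. A complex is \emph{flag} if every set of pairwise adjacent vertices is a face. It is \emph{pure} of dimension $d$ if all its maximal faces, called facets, have $d+1$ vertices. A \emph{hole} is an induced cycle of length at least four in the $1$-skeleton. By Reisner's criterion (see \cite{BH}, Ch.~5), a complex $X$ is Cohen--Macaulay over a field $K$ if and only if the link $Y$ of every face, including the empty one, satisfies $\widetilde H_i(Y;K)=0$ for all $i<\dim Y$.

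Our main result is the following.
\begin{theorem}\label{main}
Let $d\geq1$ and $\ell\geq4$, set $q=2\ell-6$, and let $p>\ell q^d$ be a prime.

(i) There exists a pure $d$-dimensional flag complex $X$ with no holes of length at most $\ell$ and with at most
\begin{equation}\label{size}
p^{\,2(d+1)^{q^d}}
\end{equation}
vertices, in which every $(d-1)$-dimensional face lies in exactly $p$ facets. Moreover, $H_d(X;K)\neq0$ for every field $K$.

(ii) If, in addition, $p>(2d)^{2^{q-1}}$, then $X$ is Cohen--Macaulay over every field of characteristic zero.
\end{theorem}

Note that for fixed $d$ and $\ell$ the number of vertices is polynomial in the thickness $p$. On the other hand, when $\ell$ is fixed, Bertrand's postulate gives a prime which satisfies both conditions and has $\log p=O(d)$. With this choice the number $n_d$ in (\ref{size}) satisfies
\begin{equation}\label{asym}
\log_2\log_2\log_2n_d=(1+o(1))\,d\log_2q\quad\text{ as }\ d\to\infty .
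\end{equation}

Next, let $K$ be a field and $R=K[x_1,\dots,x_n]$. An \emph{edge ideal} $J\subset R$ is an ideal generated by squarefree quadratic monomials. Equivalently, it is the Stanley--Reisner ideal of a flag complex $X$. It has property $N_r$ if $\mathrm{Tor}_i^R(R/J,K)$ is concentrated in degree $i+1$ for $1\leq i\leq r$. Thus $N_2$ means that $J$ has linear syzygies. By Theorem 2.1 in \cite{EGHP}, property $N_r$ holds if and only if $X$ has no holes of length at most $r+2$. By Hochster's formula (see \cite{BH}, Ch.~5), $\reg(R/J)$ is the largest $i+1$ such that $\widetilde H_i(Y;K)\neq0$ for some induced subcomplex $Y$ of $X$. Adding variables which do not appear in $J$ changes neither the graded Betti numbers nor the Cohen--Macaulay property. Hence Theorem \ref{main} with $\ell=r+2$, together with (\ref{asym}), gives the following.

\begin{corollary}\label{cor-reg}
Fix $r\geq2$ and a field $K$. As $n\to\infty$, there are edge ideals $J\subset R=K[x_1,\dots,x_n]$ with property $N_r$ such that
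\[
\reg(R/J)\geq(1-o(1))\frac{\log\log\log n}{\log(2r-2)} .
\]
When $K$ has characteristic zero, $R/J$ can be taken to be Cohen--Macaulay.
\end{corollary}

Recall also that the right-angled Coxeter group $W_X$ of a flag complex $X$ is generated by one involution for each vertex, subject to the relations that adjacent vertices commute. It is word hyperbolic if and only if $X$ has no holes of length four. Its virtual cohomological dimension is at most $\dim X+1$, with equality when $H^{\dim X}(X;\bbZ)\neq0$. We refer to Sections 12.6 and 8.5 in \cite{Dav} for these facts. Taking $\ell=4$ we obtain

\begin{corollary}\label{cor-cox}
As $n\to\infty$, there are word hyperbolic right-angled Coxeter groups with at most $n$ Coxeter generators and with virtual cohomological dimension at least $(1-o(1))\log_2\log_2\log_2n$.
\end{corollary}

We now describe the complex $X$. Let $d,\ell,q$ and $p$ be as in Theorem \ref{main}. Set $A=\{0,1,\dots,d\}$ and $c_j=q^{j-1}$ for $j\geq1$. Let $\ff$ be the free Lie algebra over $\bbF_p$ with generators $e_a$, $a\in A$. It is graded by multidegrees $\al=(\al_a)_{a\in A}$, and we write $|\al|=\sum_a\al_a$ for the total degree and $\supp\al=\{a:\al_a>0\}$. Let $L$ be the quotient of $\ff$ by the ideal generated by all the components
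\begin{equation}\label{rel}
\ff_\al\quad\text{ with }\quad|\al|>c_{|\supp\al|} .
\end{equation}
Then $L=\bigoplus_\al L_\al$ is graded and nilpotent of class at most $q^d<p$. We adjoin the grading derivations, that is, we consider the Lie algebra
\[
\hL=L\oplus\bigoplus_{a\in A}\bbF_pD_a,\qquad[D_a,D_b]=0,\qquad[D_a,x]=\al_ax\ \text{ for }x\in L_\al,
\]
in which the $D_a$'s have degree $0$. The Baker--Campbell--Hausdorff formula turns $L$ into a finite $p$-group $G=\{\exp x:x\in L\}$, and $\exp x$ acts on $\hL$ by the automorphism $\exp(\ad x)$ (see Section \ref{sec-exp}).

The vertices of $X$ are the elements $gD_a\in\hL$, where $g\in G$ and $a\in A$. The faces of $X$ are the sets of pairwise commuting vertices, so $X$ is flag by definition. Since $gD_a\in D_a+L$, the letter $a$ is determined by the vertex, and we call it the \emph{type} of the vertex.

The absence of holes will follow from the next result.
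\begin{theorem}\label{path}
Let $3\leq m\leq\ell-1$ and let $y_0,y_1,\dots,y_m$ be vertices of $X$ such that $y_i$ and $y_{i+1}$ are adjacent for $0\leq i<m$. Suppose that
\begin{equation}\label{turn}
[y_{i-1},y_{i+1}]\neq0\quad\text{ for }\ 1\leq i\leq m-1 .
\end{equation}
Then $[y_0,y_m]\neq0$.
\end{theorem}

In Section \ref{sec3} we describe the faces of $X$ and derive Theorem \ref{main}(i) from Theorem \ref{path}. The latter is proved in Section \ref{sec4}, and Theorem \ref{main}(ii) is proved in Section \ref{sec5}.

\section{The complex of commuting derivations}\label{sec3}
\subsection{Exponentials and retractions}\label{sec-exp}
For $I\subset A$ set
\[
L_I=\bigoplus_{\supp\al\subset I}L_\al\qquad\text{and}\qquad\hL_I=L_I\oplus\bigoplus_{a\in A}\bbF_pD_a .
\]
Then $L_I$ is the subalgebra generated by $e_a$, $a\in I$. By (\ref{rel}), for any nonempty $I$,
\begin{equation}\label{deg}
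\text{every nonzero homogeneous element of $\hL_I$ has total degree at most $c_{|I|}$.}
\end{equation}
The sum of the $L_\al$'s with $\supp\al\not\subset I$ is an ideal of $\hL$. Therefore the projection $r_I:\hL\to\hL_I$ along this sum is a homomorphism of Lie algebras.

We will use the Lazard correspondence (see \cite{Laz}, or Ch.~9--10 in \cite{Khu}). The terms of degree less than $p$ in the Baker--Campbell--Hausdorff series have denominators prime to $p$. They define a group law on any Lie algebra over $\bbF_p$ of class less than $p$. The subgroups of the resulting group are exactly the Lie subalgebras, and the two notions of nilpotency class agree. In particular, $G_I=\exp L_I$ is a subgroup of $G$, and it is generated by the subgroups $G_{\{a\}}$, $a\in I$. The relations (\ref{rel}) have degree at least two, so $G_{\{a\}}=\exp(\bbF_pe_a)$ has order $p$. We write
\[
G^a=G_{A\setminus\{a\}} .
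\]

Call a representation $\sigma$ of $L$ on a space $V$ \emph{admissible} if $V$ is graded with degrees in $\{0,1,\dots,p-1\}$ and each $\sigma(e_a)$ raises the degree by one. Then any product of $p$ operators from $\sigma(L)$ vanishes. Hence, by the Baker--Campbell--Hausdorff formula,
\[
\sigma(\exp x)=\sum_{n<p}\frac{\sigma(x)^n}{n!}
\]
defines a representation of $G$. The following consequences of this formula will be used without comment. A subspace which is invariant under $\sigma(e_a)$ for all $a\in I$ is $G_I$-invariant, and a vector which is killed by these operators is fixed by $G_I$. A linear map between admissible representations which intertwines the actions of $e_a$ for all $a\in I$ also intertwines the actions of $G_I$. Finally, if a tensor product of admissible representations has all its degrees below $p$, then $G$ acts on it factor by factor.

The adjoint representation of $L$ on $\hL$ is admissible by (\ref{deg}). Moreover, $[(\ad x)^iz,(\ad x)^jw]=0$ for $x\in L$ and $z,w\in\hL$ whenever $i+j\geq p$. Therefore, by the Leibniz rule, $G$ acts on $\hL$ by automorphisms.

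\subsection{The faces of $X$}
\begin{lemma}\label{faces}
(i) The stabilizer of $D_a$ in $G$ is $G^a$.

(ii) Every set of pairwise commuting vertices is contained in $\{gD_a:a\in A\}$ for some $g\in G$.
\end{lemma}
\begin{proof}
Since $0\leq\al_a<p$ whenever $L_\al\neq0$, the centralizer of $\{D_a:a\in J\}$ in $\hL$ is $\hL_{A\setminus J}$, for any $J\subset A$.

For $x\in L$, the operator $\exp(\ad x)-1$ is the product of an invertible operator and $\ad x$. Thus $\exp x$ fixes $D_a$ if and only if $[x,D_a]=0$, which proves (i).

We prove (ii) by induction on the number of vertices. After applying an element of $G$, we can assume that the set consists of $D_a$, $a\in J$, and one more vertex $y=(\exp x)D_b$. Put $I=A\setminus J$. Then $y\in\hL_I$, and so
\[
y=r_I(y)=(\exp r_I(x))D_b .
\]
The element $g=\exp r_I(x)\in G_I$ fixes $D_a$ for every $a\in J$, and so it has the required property.
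\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}\label{sec-pf}
By Lemma \ref{faces}, the faces of $X$ are the sets $\{gD_a:a\in J\}$ with $g\in G$ and $J\subset A$. For a fixed $J$ they correspond bijectively to the cosets $gG_{A\setminus J}$. In particular, $X$ is pure of dimension $d$, adjacent vertices have different types, and the facets correspond to the elements of $G$. Under this correspondence, the facets which contain a given face form its coset. Thus every $(d-1)$-dimensional face lies in exactly $p$ facets.

It follows that $X$ has $|G|$ faces of dimension $d$ and $(d+1)|G|/p$ faces of dimension $d-1$. Since $p>\ell q^d>d+1$, the top boundary map has a nonzero kernel over any field $K$, that is, $H_d(X;K)\neq0$. The number of vertices is
\[
\sum_{a\in A}\frac{|G|}{|G^a|}\leq\frac{(d+1)|G|}p<|G|=p^{\dim L},
\]
and
\begin{equation}\label{dim}
\dim L\leq\sum_{n=1}^{q^d}(d+1)^n\leq2(d+1)^{q^d} .
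\end{equation}
Finally, suppose that $y_0,\dots,y_m$ is a hole of length $m+1\leq\ell$. Then $m\geq3$, condition (\ref{turn}) holds and $[y_0,y_m]=0$. This contradicts Theorem \ref{path}. \qed

\section{Excluding short cycles via triangular representations: proof of Theorem \ref{path}}\label{sec4}
Let $y_0,\dots,y_m$ be as in Theorem \ref{path} and let $b_i$ be the type of $y_i$. Then $b_i\neq b_{i+1}$, but the types may otherwise repeat. We first construct a representation of $L$ which depends only on the sequence of types.

\subsection{The representation}
For $1\leq i\leq m-1$ and $x\in L$ write $x^{(i)}=r_{A\setminus\{b_i\}}(x)$. Let $W_i$ be a copy of $\hL$ on which $x\in L$ acts by $\ad x^{(i)}$. Note that $G^{b_i}$ acts on $W_i$ in the usual way. Set $B_m=\bbF_p$,
\[
B_i=W_i\otimes B_{i+1}=W_i\otimes\dots\otimes W_{m-1}\quad(1\leq i\leq m-1),\qquad V=\bigoplus_{i=1}^{m-1}B_i,
\]
and let $\pi$ be the resulting representation of $L$ on $V$. We grade each $B_i$ by the sum of the total degrees of the factors. All the degrees are at most $(m-1)q^d<p$, so $\pi$ is admissible. The component of $v\in V$ in $B_i$ is denoted by $v_i$.

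For $1\leq i\leq m-2$ and $z,w\in\hL$, let $\Theta_i(z,w)$ be the operator on $V$ which vanishes on $B_j$ for $j\neq i+1$ and maps $B_{i+1}$ to $B_i$ by
\[
\Theta_i(z,w)(u\otimes\omega)=z\otimes[w,u]\otimes\omega,\qquad u\in W_{i+1},\ \omega\in B_{i+2} .
\]
By the Jacobi identity, for any $x\in L$,
\begin{equation}\label{equiv}
[\pi(x),\Theta_i(z,w)]=\Theta_i([x^{(i)},z],w)+\Theta_i(z,[x^{(i+1)},w]) .
\end{equation}
Set
\[
T_i=\Theta_i(D_{b_{i+1}},e_{b_i})\qquad\text{and}\qquad S_i=\Theta_i(D_{b_{i+1}},D_{b_i}) .
\]
Since $[D_b,e_a]=\delta_{a,b}e_a$, it follows from (\ref{equiv}) that
\begin{equation}\label{cob}
S_i\pi(e_a)-\pi(e_a)S_i=\delta_{a,b_i}T_i\quad\text{ whenever }\ a\neq b_{i+1} .
\end{equation}
Every element in the image of $S_i$ has $D_{b_{i+1}}$ as its first tensor factor. Therefore, for $2\leq i\leq m-2$,
\begin{equation}\label{zero}
S_{i-1}S_i=0,\qquad\text{and}\qquad T_{i-1}S_i=0\ \text{ whenever }\ b_{i-1}\neq b_{i+1} .
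\end{equation}

Define a representation $\rho$ of the free Lie algebra $\ff$ on $V$ by
\begin{equation}\label{rho}
\rho(e_a)=\pi(e_a)+\sum_{1\leq i\leq m-2:\ b_i=a}T_i .
\end{equation}
We regard $\pi$ as a representation of $\ff$, as well.

\subsection{Verifying the relations}
\begin{lemma}\label{factor}
The representation $\rho$ factors through $L$, and it is admissible.
\end{lemma}
\begin{proof}
Each $T_i$ raises the degree by one, so only the first assertion requires a proof. Let $I\subset A$ have $j$ elements, and let $\xi\in\ff_\al$, where $\supp\al=I$ and $|\al|>c_j$. We have to show that $\rho(\xi)=0$. When $j=1$ we have $\xi=0$, and so we assume that $j\geq2$.

The operator $T_i$ appears in $\rho(e_a)$ for some $a\in I$ only when $b_i\in I$. We split these indices $1\leq i\leq m-2$ into two sets,
\[
\cG=\{i:b_i\in I,\ b_{i+1}\in I\}\qquad\text{and}\qquad\cB=\{i:b_i\in I,\ b_{i+1}\notin I\} .
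\]
For $a\in I$, let $P_a$ be the sum of the $T_i$'s with $i\in\cG$ and $b_i=a$, and let $Q_a$ be the corresponding sum over $\cB$. Then $\rho(e_a)=\pi(e_a)+P_a+Q_a$.

We first remove the $Q_a$'s by a conjugation. Set $S=\sum_{i\in\cB}S_i$ and let $a\in I$. Then $a\neq b_{i+1}$ for every $i\in\cB$, and so (\ref{cob}) gives
\[
S\pi(e_a)-\pi(e_a)S=Q_a .
\]
A product $T_kS_i$ can be nonzero only when $k=i-1$. If $i\in\cB$ and $b_{i-1}=a$, then $b_{i-1}\neq b_{i+1}$, and this product vanishes by (\ref{zero}). Hence $(P_a+Q_a)S=0$. Similarly, $S_iT_k$ can be nonzero only when $k=i+1$, and $i+1\notin\cG$ if $i\in\cB$. Hence $SP_a=0$. Combining these three identities, we obtain
\[
\rho(e_a)(1+S)=(1+S)\big(\pi(e_a)+P_a\big),\qquad a\in I .
\]
The operator $1+S$ is invertible, since $S$ is strictly block triangular. It is therefore enough to show that $\rho'(\xi)=0$, where $\rho'$ is the representation of the free Lie algebra on $e_a$, $a\in I$, given by $\rho'(e_a)=\pi(e_a)+P_a$.

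Let $\cN_n$ be the linear span of all the products
\begin{equation}\label{prod}
\Theta_{i_1}(z_1,w_1)\cdots\Theta_{i_s}(z_s,w_s),\qquad s\geq1,
\end{equation}
in which $i_t\in\cG$, the elements $z_t\in\hL_{I\setminus\{b_{i_t}\}}$ and $w_t\in\hL_{I\setminus\{b_{i_t+1}\}}$ are homogeneous, and their total degrees add up to $n$. Then $P_a\in\cN_1$, because $b_i\neq b_{i+1}$. Clearly $\cN_n\cN_{n'}\subset\cN_{n+n'}$. By (\ref{equiv}) we also have $[\pi(x),\cN_n]\subset\cN_{n+n'}$ for every $x\in L_I$ of total degree $n'$. By induction on the length of brackets it follows that
\[
\rho'(\xi)-\pi(\xi)\in\cN_{|\al|} .
\]
Next, each $\Theta_i$ moves one block down, so a nonzero product (\ref{prod}) has $s\leq m-2\leq\ell-3$. Since $i_t\in\cG$, both $I\setminus\{b_{i_t}\}$ and $I\setminus\{b_{i_t+1}\}$ have $j-1$ elements. By (\ref{deg}), the degrees of $z_t$ and $w_t$ are at most $c_{j-1}$. We conclude that $\cN_n=0$ whenever
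\[
n>2(\ell-3)c_{j-1}=c_j .
\]
Finally, $\pi(\xi)=0$ because $\pi$ is a representation of $L$. Thus $\rho'(\xi)=0$.
\end{proof}

\subsection{Evaluation along the path}
By Lemma \ref{faces}(ii), for each $0\leq i\leq m-1$ there is $g_i\in G$ such that $y_i=g_iD_{b_i}$ and $y_{i+1}=g_iD_{b_{i+1}}$. After translating the path we can assume that $g_0=1$. For $1\leq i\leq m-1$ set $h_i=g_{i-1}^{-1}g_i$. By Lemma \ref{faces}(i) and (\ref{turn}),
\begin{equation}\label{turn2}
h_i\in G^{b_i}\qquad\text{and}\qquad[D_{b_{i-1}},h_iD_{b_{i+1}}]=g_{i-1}^{-1}[y_{i-1},y_{i+1}]\neq0 .
\end{equation}
Put $g=g_{m-1}=h_1\cdots h_{m-1}$, so that $y_0=D_{b_0}$ and $y_m=gD_{b_m}$. Consider the vector $u\in V$ and the linear map $\lambda:V\to B_1$ given by
\[
u=D_{b_m}\in B_{m-1}\qquad\text{and}\qquad\lambda(v)=(\ad D_{b_0}\otimes1)v_1,
\]
where $\ad D_{b_0}$ acts on the first tensor factor. By Lemma \ref{factor}, $\rho$ defines a representation of $G$. Theorem \ref{path} is a consequence of the following two lemmas.

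\begin{lemma}\label{vanish}
If $[y_0,y_m]=0$ then $\lambda(\rho(g)u)=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{faces} there is $h\in G$ such that $y_0=hD_{b_0}$ and $y_m=hD_{b_m}$. Then $g=hh'$, where $h\in G^{b_0}$ and $h'\in G^{b_m}$.

Let $a\neq b_m$. Since $[e_a,D_{b_m}]=0$, we have $\pi(e_a)u=0$, and also $T_{m-2}u=0$ if $b_{m-2}=a$. The other $T_i$'s vanish on $B_{m-1}$. Thus $\rho(e_a)u=0$, and so $\rho(h')u=u$.

Now let $a\neq b_0$. Then $\ad D_{b_0}\otimes1$ commutes with $\pi(e_a)$ on $B_1$. It also kills the image of $T_1$, since $[D_{b_0},D_{b_2}]=0$. Hence $\lambda\rho(e_a)=\pi(e_a)\lambda$, and therefore
\[
\lambda(\rho(g)u)=\lambda(\rho(h)u)=\pi(h)\lambda(u) .
\]
This is zero because $m\geq3$, so that $u_1=0$.
\end{proof}

\begin{lemma}\label{nonvanish}
We have $\lambda(\rho(g)u)\neq0$.
\end{lemma}
\begin{proof}
The only off-diagonal term in (\ref{rho}) with values in $B_j$ is $T_j$, and it appears only in $\rho(e_{b_j})$. Therefore, for $1\leq j\leq m-1$,
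\begin{equation}\label{proj}
(\rho(h)v)_j=\pi(h)v_j\quad\text{ for all }\ h\in G^{b_j}\text{ and }v\in V .
\end{equation}
For $2\leq j\leq m-1$ consider the subspace
\[
Z_j=\{v\in V:\ v_{j-1}=S_{j-1}v_j\ \text{ and }\ v_i=0\text{ for all }i<j-1\} .
\]
Then $u\in Z_{m-1}$, since $S_{m-2}u=0$. By the first identity in (\ref{zero}) we also have $Z_{j+1}\subset Z_j$.

We claim that $Z_j$ is invariant under $\rho(G^{b_j})$. Indeed, let $a\neq b_j$, $v\in Z_j$ and $v'=\rho(e_a)v$. Then $v'_j=\pi(e_a)v_j$, and by (\ref{cob}),
\[
v'_{j-1}=\pi(e_a)S_{j-1}v_j+\delta_{a,b_{j-1}}T_{j-1}v_j=S_{j-1}v'_j .
\]
When $j\geq3$ we have $v'_{j-2}=\delta_{a,b_{j-2}}T_{j-2}S_{j-1}v_j$. This vanishes by (\ref{zero}), because $a=b_{j-2}$ implies that $b_{j-2}\neq b_j$. The components of $v'$ with smaller indices clearly vanish, and the claim follows.

Set $u^{(j)}=\rho(h_j\cdots h_{m-1})u$, and let $w_j$ be the component of $u^{(j)}$ in $B_j$. By the above, $u^{(j)}\in Z_j$ for $2\leq j\leq m-1$. Together with (\ref{proj}) this yields
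\[
w_{m-1}=h_{m-1}D_{b_m}\qquad\text{and}\qquad w_j=\pi(h_j)S_jw_{j+1},\quad1\leq j\leq m-2 .
\]
Recall that $h_j$ acts on $W_j$ in the usual way. By downward induction on $j$ we obtain that $w_j=h_jD_{b_{j+1}}\otimes\omega_j$, where $\omega_{m-1}=1\in B_m$ and
\[
\omega_j=\pi(h_j)\big([D_{b_j},h_{j+1}D_{b_{j+2}}]\otimes\omega_{j+1}\big)\in B_{j+1} .
\]
The operators $\pi(h_j)$ are invertible, and a tensor product of nonzero vectors is nonzero. Hence (\ref{turn2}) implies that $\omega_j\neq0$ for every $j$. Applying (\ref{turn2}) once more, we conclude that
\[
\lambda(\rho(g)u)=[D_{b_0},h_1D_{b_2}]\otimes\omega_1\neq0 . \qedhere
\]
\end{proof}

This completes the proofs of Theorem \ref{path} and Theorem \ref{main}(i).

\begin{remark}
The nilpotency class of $L$ is only exponential in $d$. A doubly exponential bound on the number of vertices would follow if $L$ could be replaced by a Lie algebra with the same properties whose dimension is polynomial in its class, in place of (\ref{dim}). We do not know whether this is possible.
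\end{remark}

\section{Additional results}\label{sec5}
\subsection{The Cohen--Macaulay property: proof of Theorem \ref{main}(ii)}
We first recall the following form of Garland's vanishing theorem (see \cite{Gar}, \cite{BS} and, for this formulation, \cite{Opp}). The complex itself is counted as the link of the empty face.

\begin{lemma}\label{garland}
Let $Y$ be a pure complex of dimension $n\geq1$ in which all the links of dimension at least one are connected. Suppose that in every one-dimensional link the second largest eigenvalue of the simple random walk is less than $1/n$. Then $\widetilde H^i(Y;\bbR)=0$ for all $i<n$.
\end{lemma}

We will also need an estimate on the angle between spaces of fixed vectors. The argument is the one used in \cite{EJ} and \cite{EJK}, and we include it since it is short.

\begin{lemma}\label{angle}
Let $H$ be a finite $p$-group of class at most $s$ which is generated by two subgroups $P$ and $Q$. Consider a finite dimensional unitary representation of $H$ with no nonzero invariant vectors. If $v$ is fixed by $P$ and $w$ is fixed by $Q$, then
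\[
|\langle v,w\rangle|\leq2p^{-1/2^{s-1}}\|v\|\,\|w\| .
\]
\end{lemma}
\begin{proof}
Let $\ve_s$ be the best constant in this inequality over all such groups and representations. By the Cauchy--Schwarz inequality it is enough to consider irreducible representations. In a nontrivial one-dimensional representation one of $v$ and $w$ must vanish. In particular, $\ve_1=0$.

Otherwise, the dimension $N$ is at least $p$. Assume that $\|v\|=\|w\|=1$, and let $\Pi_v$ and $\Pi_w$ be the orthogonal projections onto $v$ and $w$. The group $H$ acts by conjugation on the space of traceless operators, equipped with the Hilbert--Schmidt inner product. By Schur's lemma this action has no nonzero invariant vectors and is trivial on the center of $H$. Thus it factors through a group of class at most $s-1$. The operators $\Pi_v-N^{-1}\mathrm{Id}$ and $\Pi_w-N^{-1}\mathrm{Id}$ have norm at most one and are fixed by $P$ and $Q$, respectively. Therefore,
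\[
|\langle v,w\rangle|^2=\frac1N+\big\langle\Pi_v-N^{-1}\mathrm{Id},\,\Pi_w-N^{-1}\mathrm{Id}\big\rangle\leq\frac1p+\ve_{s-1} .
\]
Hence $\ve_s^2\leq p^{-1}+\ve_{s-1}$, and the lemma follows by induction on $s$.
\end{proof}

We now prove Theorem \ref{main}(ii). Every face of $X$ is a translate of $\{D_a:a\notin I\}$ for some $I\subset A$. Let $Y_I$ be the link of this face. By Section \ref{sec-pf}, it is pure of dimension $|I|-1$, and its facets correspond to the elements of $G_I$. When $|I|\geq2$, the facets corresponding to $g$ and $gh$ have a common vertex for any $a\in I$ and $h\in G_{\{a\}}$. Since these subgroups generate $G_I$, the link $Y_I$ is connected.

Next, let $I=\{a,b\}$, $H=G_I$, $P=G_{\{a\}}$ and $Q=G_{\{b\}}$. Then $Y_I$ is the $p$-regular bipartite graph with vertex classes $H/P$ and $H/Q$ and with edge set $H$. Functions on the two vertex classes are the $P$-fixed and the $Q$-fixed vectors in the right regular representation of $H$. The second largest eigenvalue of the random walk is therefore at most the supremum of $|\langle v,w\rangle|$ over unit vectors $v$ and $w$ of these two kinds which are orthogonal to the constants. By (\ref{deg}) the class of $H$ is at most $c_2=q$. Hence, by Lemma \ref{angle} and the assumption on $p$, this eigenvalue is at most
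\[
2p^{-1/2^{q-1}}<\frac1d .
\]
Thus Lemma \ref{garland} applies to every link $Y_I$ of positive dimension. Betti numbers are the same over all fields of characteristic zero, and so Theorem \ref{main}(ii) follows from Reisner's criterion. \qed

\subsection{Finite groups without short coset cycles}
The following notion is due to Otto \cite{Ott}, who constructed finite groups generated by involutions which have no short coset cycles. A \emph{coset cycle} of length $n\geq2$ in $G$ is a sequence of pairs $(g_i,I_i)$, $i\in\bbZ/n\bbZ$, with $g_i\in G$ and $I_i\subset A$, such that for every $i$,
\[
g_{i+1}\in g_iG_{I_i}\qquad\text{and}\qquad g_iG_{I_{i-1}\cap I_i}\cap g_{i+1}G_{I_i\cap I_{i+1}}=\emptyset .
\]
Our construction gives such groups of triply exponential order, with generators of order $p$ in place of involutions.

\begin{corollary}
Let $d\geq1$ and $N\geq2$, set $q=4N-6$, and let $p>2Nq^d$ be a prime. Then the group $G$ constructed with $\ell=2N$ is generated by $d+1$ elements of order $p$, has order at most $p^{2(d+1)^{q^d}}$, and has no coset cycles of length at most $N$.
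\end{corollary}
\begin{proof}
Only the last assertion requires a proof. Suppose that $(g_i,I_i)$ is a coset cycle of length $n\leq N$, and let $\sigma_i=\{g_iD_a:a\notin I_i\}$. Then $\sigma_{i-1}\cup\sigma_i$ is a face, and the facets which contain it form the coset $g_iG_{I_{i-1}\cap I_i}$. By the definition of a coset cycle, $\sigma_{i-1}\cup\sigma_i\cup\sigma_{i+1}$ is not a face for any $i$. In particular, $U=\bigcup_i\sigma_i$ is nonempty.

A hole meets each $\sigma_i$ in at most two vertices, so a hole contained in $U$ would have length at most $2n\leq\ell$. Hence the graph induced on $U$ is chordal, and so it has a vertex $y$ whose neighbors in $U$ are pairwise adjacent. Choose $i$ such that $y\in\sigma_i$. Every vertex of $\sigma_{i-1}\cup\sigma_i\cup\sigma_{i+1}$ is equal or adjacent to $y$. Since $X$ is flag, this set is a face, which is a contradiction.
\end{proof}

\end{document}
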